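\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Holomorphic projective connections in every dimension]{Holomorphic projective
connections on compact complex manifolds of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
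We classify the holomorphic projective connections on compact K\"ahler manifolds of every
dimension. Such a connection is flat unless the manifold is a finite \'etale quotient of a torus,
as conjectured by Biswas and Dumitrescu. Their corresponding conjecture for arbitrary compact
complex manifolds turns out to be false in each dimension at least three. We also show, in every
dimension, that a compact complex manifold with trivial canonical bundle and a holomorphic
projective connection has infinite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Every compact Riemann surface carries a holomorphic projective structure. From dimension two on,
even the curved version of such a structure, a holomorphic projective connection, is rare.
Kobayashi and Ochiai \cite{KO} showed that the only K\"ahler--Einstein manifolds carrying one are
the \emph{standard examples}: $\CP^n$, compact ball quotients, and finite \'etale quotients of tori.

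Jahnke and Radloff \cite{JR1} found one more class among projective threefolds, namely families
of false elliptic curves over compact Shimura curves. Later they classified, in every dimension,
the projective manifolds with a \emph{flat} holomorphic projective connection \cite{JR2}.
As for the connections themselves, they are all flat on compact surfaces \cite{Du2}. Biswas and
Dumitrescu \cite{BD} proved that on a projective threefold they are flat, unless the threefold is
covered by an abelian variety. Their proof goes through the list of \cite{JR1}. They conjectured
that flatness holds on every compact K\"ahler manifold with $c_1\neq0$ \cite[Conjecture 5]{BD}.

We prove this conjecture by means of the following classification (see Section \ref{proofs}).

\begin{theorem}\label{main}
Let $\phi$ be a holomorphic projective connection on a compact K\"ahler manifold $M$ of dimension
$n\geq2$. Then one of the following holds:
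\begin{enumerate}
\item $M=\CP^n$ and $\phi$ is the standard connection;
\item $M$ is a ball quotient and $\phi$ is the standard connection;
\item $M$ is a finite \'etale quotient of a torus, on which $\phi$ is represented by a translation
invariant affine connection;
\item $(M,\phi)$ is the quotient of the domain $\cH\times\C^{n-1}\subset\CP^n$, with its standard
connection, by a discrete group of projective transformations. Here $\cH$ is the upper half-plane.
\end{enumerate}
In particular, $\phi$ is flat whenever $c_1(M)\neq0$ in ${\rm H}^2(M,\R)$.
\end{theorem}

In case (3) the general connection is not flat when $n\geq3$ \cite[Theorem 1]{BD}. Case (4) is
described by the next result, which for $n=3$ contains \cite[Theorem 2]{BD}. Kuga families are
recalled in Section \ref{kuga}.

\begin{theorem}\label{torsors}\mbox{}
\begin{enumerate}
\item[(i)] In case {\rm(4)} of Theorem \ref{main}, the dimension $n$ is odd, and a finite \'etale
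cover of $M$ is a torsor under a Kuga family over a compact Shimura curve.
\item[(ii)] Let $J\to\Sigma$ be a Kuga family of relative dimension $g$, with bundle of Lie algebras
$\cV$. On any torsor under $J$, the holomorphic projective connections form a nonempty affine space
over ${\rm H}^0(\Sigma,K_\Sigma^2\otimes\cV)$, of dimension $2g({\rm genus}(\Sigma)-1)$. They are all
flat, and the fibers are totally geodesic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a compact complex manifold of dimension $n\geq2$ which is K\"ahler or, more generally,
in the Fujiki class $\mathcal C$. The following are equivalent:
\begin{enumerate}
\item[(a)] $M$ has a holomorphic projective connection;
\item[(b)] $M$ has a flat holomorphic projective connection;
\item[(c)] some finite \'etale cover of $M$ is $\CP^n$, a ball quotient, a torus, or a torsor under
a Kuga family.
\end{enumerate}
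If they hold, then $M$ is K\"ahler. It is a standard example if $n$ is even, and it is $\CP^n$ if
it is simply connected.
\end{corollary}

For arbitrary compact complex manifolds, Biswas and Dumitrescu proposed a holomorphic form of the
projective Lichnerowicz conjecture: a holomorphic projective connection which is not represented by
a global holomorphic affine connection should be flat \cite[Conjecture 4]{BD}. This holds for
surfaces by \cite{Du2}. It fails in all higher dimensions (see Section \ref{hopfsection}).

\begin{theorem}\label{hopf}
For every $n\geq3$ there is a compact complex manifold $M$ of dimension $n$, with $c_1(M)\neq0$ in
${\rm H}^2(M,\R)$, which has a non-flat holomorphic projective connection and has no holomorphic
affine connection.
\end{theorem}

The next statement, on the other hand, needs no K\"ahler hypothesis. It was proved for threefolds
in \cite[Theorem 6]{BD} and conjectured there in general (see Section \ref{scsection}).

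\begin{theorem}\label{sc}
A compact complex manifold of dimension $n\geq2$ with trivial canonical bundle and a holomorphic
projective connection has infinite fundamental group.
\end{theorem}

It is also conjectured in \cite{BD} that $\CP^n$ is the only simply connected compact complex manifold
with a holomorphic projective connection. We do not settle this for manifolds outside the class
$\mathcal C$ with nontrivial canonical bundle.

The plan of the proof of Theorem \ref{main} comes from \cite{JR2}. There, Zuo's theorem \cite{Zu}
is applied to the monodromy of the projective structure to produce a fibration by abelian varieties,
a theorem of Koll\'ar is used to make it smooth, and an Arakelov inequality shows that the base is a curve.
The first two steps use flatness and projectivity. We replace the monodromy of the structure by that
of its local Killing fields. These need not be transitive, but by Gromov's theory \cite{Gr,Du1} their
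orbits are separated by meromorphic functions, and we show that these functions force positivity of
$K_M$. We then show that the translations of the general fibers are Killing fields. They therefore
extend to all of $M$, and this excludes degenerate fibers.

The abundance conjecture, for which a proof has recently been announced \cite{OA}, is not used.
Two of our inputs are cited as preprints. Ou's theorem \cite{Ou} enters only through (F4) below,
and only for non-projective $M$. The K\"ahler criterion of \cite{HLX} serves only to extend
Corollary \ref{cor} from K\"ahler manifolds to the class $\mathcal C$.

Section \ref{prelim} contains the definitions and three lemmas on Killing fields. The fibration is
constructed in Section \ref{fibsection} and identified in Section \ref{basesection}. Sections
\ref{hopfsection} and \ref{scsection} concern non-K\"ahler manifolds. A curvature computation is
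left to the Appendix.

\section{Holomorphic projective connections}\label{prelim}

\subsection{Definitions and known results}

Manifolds are connected. A \emph{holomorphic projective connection} on a complex manifold $M$ of
dimension $n\geq2$ is given by local torsionfree holomorphic affine connections which differ on
overlaps by tensors of the form $\theta(X)Y+\theta(Y)X$, with $\theta$ a holomorphic one-form.
Two such collections are identified if their union is again one. The connection is \emph{flat} if it
is locally isomorphic to that of $\CP^n$. We use the following facts.

\begin{itemize}
\item[(F1)] The difference of two holomorphic projective connections is a trace-free holomorphic
section of $S^2T^*M\otimes TM$, and any such section can be added to a connection. Given a holomorphic
volume form, there is a unique representative for which it is parallel \cite[Lemmas 7 and 8]{BD}.
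\item[(F2)] If $M$ is compact K\"ahler with a holomorphic projective connection, then
$2(n+1)c_2(M)=nc_1(M)^2$ in real cohomology \cite{KO}.
\item[(F3)] If such an $M$ contains a rational curve, then $M=\CP^n$ \cite{JR1}. If $K_M$ is nef and
big, then $M$ is projective and is a ball quotient \cite[Section 3]{JR2}. In both cases the connection
is the standard one \cite[Theorem 1]{BD}.
\item[(F4)] A compact K\"ahler manifold without rational curves has nef canonical bundle. For
projective manifolds this is Mori's theorem. In general it follows from \cite[Theorem 1.3]{CH}
and \cite[Theorem 1.1]{Ou}.
\end{itemize}

\subsection{Kuga families}\label{kuga}

Let $\mathfrak H_g$ be the Siegel upper half-space. A \emph{Kuga family} is a polarized abelian
scheme $J\to\Sigma$ of relative dimension $g\geq1$, over a compact curve of genus at least two, whose period
map $\cH\to\mathfrak H_g$ is $t\mapsto tI_g$ in a suitable real symplectic basis. The stabilizer
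of the curve $\{tI_g\}$ in ${\rm Sp}(2g,\R)$ is ${\rm SL}(2,\R)\cdot{\rm O}(g)$. So $J$ is a quotient
of $\cH\times\C^g$ by projective transformations
\[
(t,z)\longmapsto\Big(\frac{at+b}{ct+d},\ \frac{\rho z+u+tv}{ct+d}\Big),
\qquad \rho\in{\rm O}(g),\quad u,v\in\R^g .
\]
Its bundle of Lie algebras is $\cV=K_\Sigma^{-1/2}\otimes W$, with $W$ flat and unitary.
In particular $J$ attains the Arakelov bound $2\deg\cV^*=g\deg K_\Sigma$. Viehweg and Zuo \cite{VZ1}
classified these families; see also \cite[Theorem 0.2]{JR2} and the discussion after it. Up to
\'etale base change and isogeny, they are fiber powers of explicit families over quaternionic Shimura
curves, whose fibers have dimension $2^k$ with $k\geq1$. Hence $g$ is even.

\subsection{Killing fields and their first integrals}

The germs of holomorphic vector fields preserving $\phi$, called \emph{Killing fields}, form a local
system $\fk$ of finite dimensional Lie algebras on all of $M$ \cite{Am,Gr}.

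A \emph{holomorphic tensor} is a global section of some $TM^{\otimes p}\otimes T^*M^{\otimes q}$.
We call a meromorphic function $h$ \emph{tensorial} if $hs$ is holomorphic for some nonzero holomorphic
tensor $s$. By taking tensor products, one $s$ can be chosen for finitely many tensorial functions.
The next lemma is the theorem of Gromov and Dumitrescu on Killing orbits \cite{Gr,Du1}, with the
additional remark that the first integrals are tensorial.

\begin{lemma}\label{integrals}
Let $S$ be a finite, possibly empty, set of global Killing fields of $(M,\phi)$, and let
$\fk'\subset\fk$ be its centralizer. There are meromorphic functions $h_1,\dots,h_e$ on $M$ whose
differentials at a general point $x$ are independent and have common kernel
$\{\xi(x)\mid\xi\in\fk'\}$. Moreover there is a nonzero $\fk'$-invariant holomorphic tensor $s$ such that
every $h_js$ is holomorphic.
\end{lemma}

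\begin{proof}
Let $(E,\eta)$ be the normal Cartan connection of $\phi$ \cite{KO}. Thus $E\to M$ is a principal bundle
whose group $P={\rm GL}(n,\C)\ltimes\C^n$ is a point stabilizer in ${\rm PGL}(n+1,\C)$, the quotient
$E/\C^n$ is the frame bundle, and $\eta$ is an equivariant holomorphic parallelism of $E$. Killing fields
$\xi$ correspond to local vector fields $\widetilde\xi$ on $E$ preserving $\eta$.

Consider the curvature function of $\eta$, the functions $\eta(\widetilde\xi)$ for $\xi\in S$, and their
derivatives of order at most $r$ along the parallelism. Together they form a $P$-equivariant
holomorphic map $\Phi$ from $E$ to a rational $P$-module. For large $r$, the kernel of $d\Phi$ at a
general point consists of the values of the $\widetilde\xi$ with $\xi\in\fk'$. This is Cartan's theorem
on the symmetries of a parallelism; see \cite{Gr,Me}.

Let $Z$ be the Zariski closure of $\Phi(E)$, an irreducible affine $P$-variety. By Rosenlicht's theorem
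there are invariant rational functions $r_1,\dots,r_m$ on $Z$ whose differentials have, at a general point,
the tangent space of the $P$-orbit as common kernel. The functions $r_j\circ\Phi$ descend to meromorphic
functions $h_j$ on $M$. At a general point of $E$ the common kernel of the $d(r_j\circ\Phi)$ is the sum
of $\ker d\Phi$ and the vertical space. Keeping a maximal subfamily with independent differentials
proves the first assertion.

The ideal $\{q\in\C[Z]\mid qr_j\in\C[Z]\text{ for all }j\}$ is nonzero and $P$-stable. So it contains an
irreducible $P$-submodule $Q$, on which the unipotent radical $\C^n$ acts trivially. The bundle associated
with $Q^*$ is therefore a direct summand of a tensor bundle. The formula $s(u)(q)=q(\Phi(u))$, for
$u\in E$ and $q\in Q$, defines a nonzero $\fk'$-invariant section of it. Finally
$(h_js)(u)(q)=(r_jq)(\Phi(u))$ is holomorphic.
\end{proof}

\subsection{Families of tori}

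Let $\mathcal A\to U$ be a proper holomorphic submersion onto a ball, whose fibers are complex tori, and
let $\Lambda$ be the first homology group of a fiber. After choosing a section, $\mathcal A=\cV/\Lambda$,
where $\cV$ is the bundle of Lie algebras and $\Lambda\subset{\rm H}^0(U,\cV)$. Each
$\lambda\in\Lambda_\R=\Lambda\otimes\R$ thus defines a vertical holomorphic vector field $\xi_\lambda$,
independent of the section. These fields generate an action of the compact group
$\T=\Lambda_\R/\Lambda$ by biholomorphisms, simply transitive on each fiber.

\begin{lemma}\label{translations}
Every holomorphic projective connection $\phi$ on $\mathcal A$ is $\T$-invariant.
\end{lemma}

\begin{proof}
The bundle $T\mathcal A$ is an extension of the pull-back of $TU$ by that of $\cV$. So
$S^2T^*\mathcal A\otimes T\mathcal A$ has a $\T$-invariant filtration whose graded pieces are pulled back
from $U$. Holomorphic sections of these pieces come from $U$ and are $\T$-invariant. Hence $\T$ acts
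unipotently on ${\rm H}^0(\mathcal A,S^2T^*\mathcal A\otimes T\mathcal A)$, and an element $a\in\T$ of
finite order $m$ acts trivially. It follows that $m(a^*\phi-\phi)=(a^m)^*\phi-\phi=0$. Elements of finite
order are dense in $\T$.
\end{proof}

\begin{lemma}\label{normalform}
Let $U\subset\C$ be a simply connected domain, let $g\geq1$, and let $\phi_0$ be the standard projective
connection on $U\times\C^g$. Let $\phi$ be a holomorphic projective connection invariant under all maps
$(t,z)\mapsto(t,z+u+tv)$ with $u,v\in\R^g$. Then
\[
\phi=\phi_0+dt^2\otimes w(t)\cdot\partial_z
\]
for a holomorphic map $w\colon U\to\C^g$. If $\chi''=w$, then $\phi$ is the pull-back of $\phi_0$ by
$(t,z)\mapsto(t,z+\chi(t))$.
\end{lemma}

\begin{proof}
The trace-free tensor $\Theta=\phi-\phi_0$ is invariant under the fields $(u+tv)\cdot\partial_z$ for real
$u,v$, and hence for complex $u,v$. In particular it does not depend on $z$. The field
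$(t-t_0)v\cdot\partial_z$ vanishes along $t=t_0$, with linear part $dt\otimes v$. Invariance under it gives
\[
dt(\Theta(X,Y))\,v=dt(X)\,\Theta(v,Y)+dt(Y)\,\Theta(X,v)
\]
for every vertical vector $v$. For $X=Y=\partial_t$ we get $\Theta(\partial_t,v)=cv$, where
$2c=dt(\Theta(\partial_t,\partial_t))$. For $X=\partial_t$ and $Y$ vertical we then get $\Theta(v,Y)=0$. So
\[
\Theta(X,Y)=c\,\big(dt(X)Y+dt(Y)X\big)+dt(X)\,dt(Y)\,w
\]
with $w$ vertical, and $c=0$ because $\Theta$ is trace-free. The geodesic equations of the corresponding
affine connection are $\ddot t=0$ and $\ddot z+w(t)\dot t^2=0$. They say that $t$ and $z+\chi(t)$ are affine
functions of the parameter.
\end{proof}

\section{A fibration by tori on K\"ahler manifolds}\label{fibsection}

We write line bundles and their real Chern classes additively. The first lemma bounds tensorial
functions by the canonical class. Its curvature estimate is that of Enoki \cite{En}.

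\begin{lemma}\label{positivity}
Let $M$ be a compact K\"ahler manifold with $K_M$ nef. Let $L$ be an invertible subsheaf of
$TM^{\otimes p}\otimes T^*M^{\otimes q}$, with a linear system whose base locus has codimension at least
two. Let $\pi\colon\widehat M\to M$ be a resolution of the base ideal by blow-ups, and write
$\pi^*L=H+D$, with $H$ free and $D$ effective and exceptional. Then $\pi^*K_M-\varepsilon(H+D)$ is
pseudoeffective for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\omega$. For $t>0$, the Aubin--Yau theorem \cite{Ya} gives a K\"ahler form $\omega_t$
in the class $2\pi K_M+t[\omega]$ with $\Ric\omega_t=-\omega_t+t\omega$. The mean curvature of $TM$
for $\omega_t$ is $-{\rm Id}+\chi_t$, where $\chi_t\geq0$ has trace $\tr_{\omega_t}(t\omega)$. So the
eigenvalues of the mean curvature of the tensor bundle are at most $q+p\tr\chi_t$. The Chern--Weil
inequality for the subsheaf $L$ gives
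\[
2\pi n\,L\cdot[\omega_t]^{n-1}\leq q[\omega_t]^n+pn\,t[\omega]\cdot[\omega_t]^{n-1}
\leq(q+pn)[\omega_t]^n ,
\]
the last step because $K_M$ is nef. Put $\alpha_t=\pi^*[\omega_t]$. Since
$H\cdot\alpha_t^{n-1}=L\cdot[\omega_t]^{n-1}$, there is $\varepsilon>0$, independent of $t$, with
$\alpha_t^n>n(2\pi\varepsilon H)\cdot\alpha_t^{n-1}$.

By \cite{Po}, if $\alpha,\beta$ are nef and $\alpha^n>n\beta\cdot\alpha^{n-1}$, then $\alpha-\beta$ is big.
Letting $t\to0$, we find that $\pi^*K_M-\varepsilon H$ is pseudoeffective. So is its push-forward
$K_M-\varepsilon L$, and so is the pull-back of this class.
\end{proof}

\begin{proposition}\label{fibration}
Let $M$ be a compact K\"ahler manifold with $K_M$ nef, carrying a holomorphic projective connection.
After replacing $M$ by a finite \'etale cover, there are a dense Zariski open set $M^\circ\subset M$ and a
proper holomorphic submersion $f\colon M^\circ\to B^\circ$ such that:
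\begin{enumerate}
\item[(i)] $c_1(M)^d\neq0$ in real cohomology, where $d=\dim B^\circ$;
\item[(ii)] the fibers of $f$ are finite \'etale quotients of tori.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ be the Zariski closure of the monodromy group of $\fk$. By Selberg's lemma, after a finite \'etale
cover, $G$ is connected and the representation $\rho\colon\pi_1(M)\to G/{\rm Rad}(G)$ has torsion-free
image. We use Zuo's theorem \cite{Zu} in the form \cite[Th\'eor\`eme 1]{CCE}. It gives a surjective
holomorphic map $M\to{\rm Sh}_\rho$ onto a normal projective variety of general type, possibly a point,
such that $\rho$ is trivial on $\pi_1(X)$ whenever a compact manifold $X$ maps into a fiber.

The function field of ${\rm Sh}_\rho$ is generated by ratios of pluricanonical forms on a smooth model.
These forms pull back to holomorphic tensors on $M$, so the ratios are tensorial. Let $h_1,\dots,h_e$ be
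given by Lemma \ref{integrals} with $S=\emptyset$, and let $h_{e+1},\dots,h_N$ be such generators. Choose a
nonzero holomorphic tensor $s$ with all $h_js$ holomorphic. The reflexive hull $L$ of the sheaf generated by
$s,h_1s,\dots,h_Ns$ is invertible, and Lemma \ref{positivity} applies to this linear system. We take $\pi$
to be an isomorphism outside $D$.

Let $\widehat f\colon\widehat M\to B_0$ be the Stein factorization of $[1:h_1:\dots:h_N]$, let $d=\dim B_0$,
and let $\widehat\omega$ be a K\"ahler class on $\widehat M$. The classes $\pi^*K_M$ and $H$ are nef, and
$\pi^*K_M-\varepsilon H$ is pseudoeffective. Replacing one factor at a time gives
\[
(\pi^*K_M)^d\cdot\widehat\omega^{n-d}\geq\varepsilon^dH^d\cdot\widehat\omega^{n-d}>0 .
\]
This proves (i). If $d=n$ there is nothing more to prove, so let $d<n$.

Let $X$ be a general fiber of $\widehat f$. We claim that $\pi^*K_M|_X$ has zero real Chern class; compare
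\cite[Section 3]{JR2} for the flat case. Near $X$, the pull-back $\nu$ of $dh_1\wedge\dots\wedge dh_e$ is
holomorphic and nowhere zero, because the $h_j$ come from $B_0$ and $\widehat f$ is a submersion there.
Put $k=n-e$. For local Killing fields $\xi_1,\dots,\xi_k$ and a local holomorphic $n$-form $v$ on $M$,
Lemma \ref{integrals} shows that
\[
\pi^*(\iota_{\xi_1}\cdots\iota_{\xi_k}v)=c\,\nu
\]
for some function $c$, which is holomorphic because $\nu$ has no zero. The Killing fields span a space of
dimension $k$ at a general point. We thus get a nonzero holomorphic map
\[
\big(\textstyle\bigwedge^k\pi^*\fk\big)|_X\otimes_\C\cO_X\longrightarrow\pi^*K_M^{-1}|_X .
\]
Since $X$ maps to a point of ${\rm Sh}_\rho$, the monodromy of $\fk$ along $X$ lies in ${\rm Rad}(G)$. By the
Lie--Kolchin theorem, the source of this map has a filtration whose quotients are flat line bundles. One of these
quotients maps nontrivially to $\pi^*K_M^{-1}|_X$. So the nef class $\pi^*K_M|_X$ is the negative of an
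effective class, and it vanishes.

The class $H^d$ is a positive multiple of $[X]$. Intersecting $\pi^*K_M-\varepsilon(H+D)$ with
$H^d\cdot\widehat\omega^{n-d-1}$ now gives $D\cdot[X]\cdot\widehat\omega^{n-d-1}\leq0$. Hence
$D\cap X=\emptyset$. So, over a smooth dense Zariski open set $B^\circ\subset B_0$, the map $\widehat f$ is a proper
submersion defined on a Zariski open subset $M^\circ$ of $M$. Its fibers have trivial normal bundle, so
$c_1(X)=0$, and $c_2(X)=0$ by (F2). By Yau's theorem \cite{Ya} they are finite \'etale quotients of tori.
\end{proof}

\section{Projective connections on K\"ahler manifolds fibered by tori}\label{basesection}

In the next two propositions, $(M,\phi)$ and $f$ are as in Proposition \ref{fibration}, with $0<d<n$. We put
$g=n-d$ and $\Gamma=\pi_1(M)$, and we denote the universal cover by $\widetilde M$.

\begin{proposition}\label{action}
There are a simply connected complex manifold $Y$, a holomorphic map $\tau\colon Y\to\mathfrak H_g$ and an
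isomorphism $\widetilde M\simeq Y\times\C^g$ with the following properties.
\begin{enumerate}
\item[(i)] The group $\Lambda_\R=\R^g\times\R^g$ of maps $(y,z)\mapsto(y,z+u+\tau(y)v)$ preserves $\phi$ and
is normalized by $\Gamma$.
\item[(ii)] A lattice $\Lambda\subset\Lambda_\R$ is a normal subgroup of $\Gamma$, and $\Gamma/\Lambda$ acts
properly discontinuously and cocompactly on $Y$.
\item[(iii)] There is a K\"ahler form $\omega_0$, invariant under $\Gamma$ and $\Lambda_\R$, which induces the
standard symplectic form $Q$ of $\Lambda_\R$ on each orbit, and for which $Y\times\{0\}$ is orthogonal to
the orbits.
\item[(iv)] For each $\gamma\in\Gamma$ there is $\widehat\gamma\in\Lambda_\R\gamma$ preserving $Y\times\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be a fiber of $f$. The Bieberbach group $\pi_1(X)$ has a characteristic translation lattice $\Lambda$,
which is its own centralizer. For a small ball $U\subset B^\circ$, the cover of $f^{-1}(U)$ with fundamental
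group $\Lambda$ is a family of tori. By Lemma \ref{translations}, the commuting fields $\xi_\lambda$,
$\lambda\in\Lambda$, are Killing fields. They form a local subsystem of $\fk|_{M^\circ}$. Since
$\pi_1(M^\circ)\to\pi_1(M)$ is onto, it extends to a local subsystem $\Lambda\subset\fk$ on $M$.

Let $\overline M\to M$ be the cover defined by the kernel of $\Gamma\to{\rm GL}(\Lambda)$, with the pull-back
of a K\"ahler form $\omega$. The fields $\xi_\lambda$ are globally defined on $\overline M$. We show that
they are complete. Over $M^\circ$ they generate a free action of $\T=\Lambda_\R/\Lambda$. Its orbits are the
tori covering the fibers of $f$, and they all have the same volume. By Lelong's inequality and the compactness
of $M$, there are $r,c>0$ such that every ball of radius $r$ centered on an orbit meets it in volume at least $c$.
So these orbits have uniformly bounded diameter in $\overline M$. By continuity, every trajectory of
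$\xi_\lambda$ in $\overline M$ stays in a bounded set, which is relatively compact. This proves completeness.
By density, the action of $\T$ extends to $\overline M$.

Let $\omega_0$ be the average of $\omega$ under $\T$. It is invariant under the deck group, which normalizes
$\T$. Write $\lambda^\sharp=\xi_\lambda+\overline{\xi_\lambda}$. These real fields commute and preserve
$\omega_0$, so $Q(\lambda,\lambda')=\omega_0(\lambda^\sharp,\lambda'^\sharp)$ is constant on $\overline M$.
Evaluating it over $M^\circ$ shows that $Q$ is nondegenerate. Hence the action is locally free everywhere.
By continuity all orbits are complex submanifolds. They form a holomorphic foliation, spanned by the
$\xi_\lambda$.

Lift the action to an action of $\Lambda_\R$ on $\widetilde M$. The closed forms
$\iota_{\lambda^\sharp}\omega_0$ integrate to a moment map $m\colon\widetilde M\to\Lambda_\R^*$, with
$m(\lambda\cdot x)=m(x)+Q(\cdot,\lambda)$. So $Y=m^{-1}(0)$ is a submanifold, and
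$\Lambda_\R\times Y\to\widetilde M$ is a diffeomorphism. The tangent spaces of $Y$ are the orthogonal
complements of those of the orbits, so $Y$ is a complex submanifold. The group $\Gamma$ permutes the level
sets of $m$, which gives (iv). The lattice $\Lambda$ acts trivially on $\overline M$, so it lies in $\Gamma$.
The map $\widetilde M/\Lambda\to Y$ is proper, which gives (ii).

Finally choose a symplectic basis $(a_j,b_j)$ of $(\Lambda_\R,Q)$. By Riemann's bilinear relations on each
orbit, the $\xi_{a_j}$ are everywhere independent and $\xi_{b_k}=\sum_j\tau_{jk}\xi_{a_j}$, with
$\tau\colon Y\to\mathfrak H_g$ holomorphic. The required isomorphism is
$(y,z)\mapsto\exp(\sum_jz_j\xi_{a_j})(y)$.
\end{proof}

A different symplectic basis changes $\tau$ by an element of ${\rm Sp}(2g,\R)$. For any holomorphic map $\tau$
to $\mathfrak H_g$ we write
\[
\psi=-\sqrt{-1}\,\partial\dbar\log\det\im\tau\geq0 .
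\]
The following Schwarz lemma is a pointwise form of the Arakelov inequality of \cite{VZ1,VZ2}. It is proved in
the Appendix.

\begin{lemma}\label{schwarz}
Let $(Y,\omega)$ be a K\"ahler manifold with $\Ric\omega\geq-\omega$, and let $\tau\colon Y\to\mathfrak H_g$ be
holomorphic. If $\tr_\omega\psi$ attains its maximum, then $\tr_\omega\psi\leq g/2$. If $Y=\cH$, $\omega$ is
the Poincar\'e form with $\Ric\omega=-\omega$, and $\tr_\omega\psi\equiv g/2$, then $\tau(t)=tI_g$ up to
${\rm Sp}(2g,\R)$.
\end{lemma}

\begin{proposition}\label{curve}
We have $d=1$ and $Y=\cH$. In a suitable symplectic basis, $\tau(t)=tI_g$.
\end{proposition}

\begin{proof}
Identify $Y$ with $Y\times\{0\}$, so that $T\widetilde M|_Y=TY\oplus\cV$, with $\cV$ vertical. The group
$\Gamma$ acts on both summands through the maps $\widehat\gamma$. The form $\omega_Y=\omega_0|_Y$ makes
$B=Y/\Gamma$ a compact K\"ahler orbifold. The metric induced by $\omega_0$ on $\cV$ is a constant multiple of
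$(\im\tau)^{-1}$. So $\psi$ is the curvature form of $\det\cV^*$, and it descends to $B$. Put
$\kappa=-[\Ric\omega_Y]$. We claim that
\begin{equation}\label{relation}
\frac{\kappa}{d+1}=\frac{[\psi]}{g}\qquad\text{in }{\rm H}^{1,1}(B).
\end{equation}
For abelian schemes this relation is due to Jahnke and Radloff \cite{JR2}.

Over a chart of $Y$ with coordinates $y$, let $\nabla^0$ be the representative of $\phi$ for which
$dy\wedge dz$ is parallel. Write $\omega_0^n=e^{\varphi}|dy\wedge dz|^2$. The function $\varphi$ depends only
on $y$. Put $\theta=\partial\varphi/(n+1)$ and
\[
\nabla_XX'=\nabla^0_XX'+\theta(X)X'+\theta(X')X .
\]
This is the only modification of $\nabla^0$ by a $(1,0)$-form which induces the Chern connection of $\omega_0$
on the canonical bundle. So $\nabla$ is globally defined on $\widetilde M$ and is invariant under each
$\widehat\gamma$. Along $Y$, its diagonal blocks are invariant connections on $TY$ and $\cV$. Modulo
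holomorphic forms, their traces have local connection forms $(d+1)\theta$ and $g\theta$. The $(1,1)$-parts of
their curvatures therefore have traces $(d+1)\dbar\theta$ and $g\dbar\theta$. This proves \eqref{relation}.

The class $2\pi c_1(K_M)$ is the pull-back of $\kappa+[\psi]=\frac{n+1}{d+1}\kappa$. Since $\psi\geq0$,
Proposition \ref{fibration}(i) gives $\kappa^d>0$. For $\varepsilon>0$ the class
$\kappa_\varepsilon=\kappa+\varepsilon[\omega_Y]$ is K\"ahler. By the Aubin--Yau theorem for orbifolds
\cite{Fa}, it contains a K\"ahler form $\omega_\varepsilon$ with
$\Ric\omega_\varepsilon=-\omega_\varepsilon+\varepsilon\omega_Y$. Integrating the inequality of Lemma
\ref{schwarz} over $B$, we obtain
\[
d\,[\psi]\cdot\kappa_\varepsilon^{d-1}\leq\tfrac g2\,\kappa_\varepsilon^d .
\]
Letting $\varepsilon\to0$ and using \eqref{relation} gives $d/(d+1)\leq1/2$. So $d=1$.

As $\kappa$ has positive degree, $Y=\cH$. The Poincar\'e form $\omega$ represents $\kappa$, and
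$\psi\leq\frac g2\omega$ by Lemma \ref{schwarz}. By \eqref{relation} the two sides have the same integral
over $B$, so they are equal. The second part of Lemma \ref{schwarz} applies.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{torsors} and of Corollary \ref{cor}}\label{proofs}\mbox{}

\begin{proof}[Proof of Theorem \ref{main}]
By (F3) and (F4), either case (1) holds or $K_M$ is nef. In the latter case, apply Proposition
\ref{fibration}; passing to a finite cover does not change $\widetilde M$. If $d=n$, then $K_M$ is big, and
(F3) gives case (2). If $d=0$, then $M$ is covered by a torus. There $\phi$ has a global representative by (F1),
and its Christoffel symbols are constant. This is case (3).

If $0<d<n$, then Propositions \ref{action} and \ref{curve} show that $\widetilde M=\cH\times\C^{n-1}$ and that
$\phi$ satisfies the hypothesis of Lemma \ref{normalform}. So an automorphism of $\cH\times\C^{n-1}$ takes $\phi$
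to the standard connection. The deck transformations then preserve the standard connection, so they are
projective transformations. This is case (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsors}]
(i) We keep the notation above, with $g=n-1$. Pass to a subgroup of finite index of $\Gamma$ which contains
$\Lambda$, acts trivially on $\Lambda/3\Lambda$, and has torsion-free image in ${\rm PSL}(2,\R)$. Suppose that
$\gamma\in\Gamma$ acts trivially on $Y$. By Proposition \ref{action}(ii) it acts on $\Lambda$ with finite order,
hence trivially by Minkowski's lemma. Then $\widehat\gamma$ is the identity, so $\gamma\in\Lambda_\R$.
Thus the kernel of the action on $Y$ is a lattice in $\Lambda_\R$, which we again call $\Lambda$. The map
$\widetilde M/\Gamma\to\Sigma=\cH/\Gamma$ is now a smooth family of tori. It is a torsor under $J=\cV/\Lambda$.

It remains to polarize $J$. Write $\Lambda_\R=\R^2\otimes\R^g$, on which $\Gamma$ acts through
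${\rm SL}(2,\R)\cdot{\rm O}(g)$. Then
\[
\textstyle\bigwedge^2\Lambda_\R=\big(\bigwedge^2\R^2\otimes S^2\R^g\big)\oplus
\big(S^2\R^2\otimes\bigwedge^2\R^g\big).
\]
The second summand has no invariant linear form, because $S^2\R^2$ is irreducible and unbounded while
$\bigwedge^2\R^g$ is orthogonal. So every invariant alternating form is $\det\otimes b$ with $b$ symmetric.
The invariant forms make up a rational subspace containing $Q$. Hence there is an integral one with $b$ positive
definite. It is a polarization, and in a $b$-orthonormal basis the period map is still $tI_g$. So $J$ is a Kuga
family, and $g$ is even.

(ii) Cover $\Sigma$ by discs $U_a$ over which the torsor is identified with $J$, and let $\phi_a$ be the
connection obtained from the standard one on $J$. The identifications differ by translations
$z\mapsto z+\chi_{ab}(t)$. So $\phi_b-\phi_a=\pm dt^2\otimes\chi_{ab}''\cdot\partial_z$ is a cocycle with values in
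$K_\Sigma^2\otimes\cV=K_\Sigma^{3/2}\otimes W$. This bundle has no ${\rm H}^1$, by Serre duality and because $W$
is unitary. So the $\phi_a$ can be corrected to a global connection.

By Lemmas \ref{translations} and \ref{normalform}, every global connection differs from $\phi_a$ over $U_a$ by a
section of $K_\Sigma^2\otimes\cV$, is flat, and has totally geodesic fibers. The dimension is given by the
Riemann--Roch theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We first show that (a) forces a manifold $M$ in the class $\mathcal C$ to be K\"ahler. If $M$ has no rational
curve, it is K\"ahler by \cite[Corollary 1.4]{HLX}; see also \cite[Lemma 2.5]{QT}. Otherwise let
$u\colon\CP^1\to M$ be nonconstant. The Cartan connection develops $u$ to a nonconstant map
$u'\colon\CP^1\to\CP^n$, and $u^*TM\simeq u'^*T\CP^n$ is ample. The small deformations of $u$ cover an open set,
and every holomorphic two-form vanishes along them. So a K\"ahler model of $M$ has $h^{2,0}=0$, and $M$ is
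Moishezon. A Moishezon manifold with a holomorphic Cartan geometry is projective \cite[Corollary 2]{BM}.

Now (a) implies (b), (c) and the last assertions by Theorems \ref{main} and \ref{torsors}; in case (3) the
standard flat connection of the torus descends to $M$. Clearly (b) implies (a). If (c) holds, then a finite Galois
cover of $M$ has a holomorphic projective connection, by Theorem \ref{torsors}(ii) in the last case. Its average
under the Galois group, which makes sense by (F1), descends to $M$.
\end{proof}

\section{Non-flat projective connections on Hopf bundles}\label{hopfsection}

\begin{proof}[Proof of Theorem \ref{hopf}]
Let $\Sigma=\cH/\Gamma$ be a compact curve of genus at least two, with $\Gamma$ lifted to ${\rm SL}(2,\R)$. Let
$\Gamma\times\Z$ act on $\cH\times(\C^{n-1}\setminus\{0\})$ by the projective transformations
\[
(t,z)\longmapsto\Big(\frac{at+b}{ct+d},\ \frac{2^kz}{ct+d}\Big),\qquad k\in\Z .
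\]
The quotient $M$ is a bundle of Hopf manifolds over $\Sigma$, with a flat projective connection $\phi_0$.
(For $n=2$ this is a well-known non-K\"ahler elliptic surface with affine structures; see \cite{Du2}.)

Choose a nonzero holomorphic quadratic differential $q(t)\,dt^2$ on $\Sigma$. Since $n\geq3$, we can also choose a
nonzero endomorphism $A$ of $\C^{n-1}$ with trace zero. The vector field $Az\cdot\partial_z$ is invariant under
$\Gamma\times\Z$. So
\[
\phi=\phi_0+q(t)\,dt^2\otimes Az\cdot\partial_z
\]
is a holomorphic projective connection on $M$. In the coordinates $(t,z)$ it is represented by the connection with
$\nabla_{\partial_t}\partial_t=q(t)Az\cdot\partial_z$ and all other Christoffel symbols zero. Up to skew-symmetry,
the only curvature components which can be nonzero are
\[
R(\partial_{z_j},\partial_t)\partial_t=q(t)\,A\partial_{z_j}.
\]
The Ricci tensor is $q(t)(\tr A)\,dt^2=0$. So the projective Weyl tensor equals $R$, which is not zero. Hence
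$\phi$ is not flat.

The Jacobian of an element of $\Gamma$ is $(ct+d)^{-(n+1)}$. Therefore $K_M$ is, up to a flat line bundle, the
pull-back of $N=K_\Sigma^{(n+1)/2}$. A complex vector bundle of rank $n-1\geq2$ on $\Sigma$ has a smooth section
without zeros, so $M\to\Sigma$ has a smooth section. As $\deg N>0$, it follows that $c_1(M)\neq0$.

Suppose that $K_M$ has a holomorphic connection. It lifts to a $\Gamma$-invariant connection on the canonical bundle
of $\cH\times(\C^{n-1}\setminus\{0\})$, which extends across $z=0$ by Hartogs' theorem. Its restriction to
$\cH\times\{0\}$ descends to a holomorphic connection on $N$. This is impossible, since $\deg N>0$. So $M$ has no
holomorphic affine connection.
\end{proof}

\section{Simply connected manifolds with trivial canonical bundle}\label{scsection}

To prove Theorem \ref{sc}, we may pass to a finite cover. So we assume, for a contradiction, that $M$ is compact and
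simply connected, that $K_M$ is trivial, and that $\phi$ is a holomorphic projective connection on $M$.

We start as in \cite[Proposition 19]{BD}, which is based on \cite{Gr}. All Killing fields are global. They preserve
the holomorphic volume form, and hence the representative $\nabla$ of $\phi$ for which this form is parallel. Let $A$
be the connected group of automorphisms whose Lie algebra is the center of $\fk$, and let $\T$ be its maximal compact
subgroup, with Lie algebra $\ft$. The $A$-orbits are compact complex tori and coincide with the $\T$-orbits. We need
this only for a dense set of orbits, where it holds because almost every orbit has finite invariant measure and its
stabilizer has finitely many components.

For $v\in\ft_\C=\ft\otimes\C$, let $v^\sharp$ be the complexified fundamental vector field, and let $\xi_v$ be its
$(1,0)$-part, a holomorphic Killing field.

\begin{lemma}\label{free}
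The action of $\T$ is locally free.
\end{lemma}

\begin{proof}
Let $v\in\ft$ be nonzero, and let $I$ be the complex structure of $M$. The field $Iv^\sharp$ is tangent to a dense set
of $\T$-orbits. So it kills every smooth invariant function, and its flow preserves every orbit. Suppose that
$v^\sharp(x)=0$. Linearize the action of the compact stabilizer of $x$. Then $v^\sharp$ is a nonzero diagonal field
with imaginary eigenvalues, and $Iv^\sharp$ has a nonconstant trajectory tending to $x$ in forward or backward time.
Since orbits are closed, this trajectory lies in $\T x$. But $v^\sharp$ vanishes on $\T x$, a contradiction.
\end{proof}

By continuity all orbits are complex submanifolds. So $p\colon M\to B=M/\T$ is a map onto a compact complex orbifold.
Its dimension $d$ is positive, because $M$ is not a torus. The spaces $F_x=\{v\in\ft_\C\mid\xi_v(x)=0\}$ define a
holomorphic map from $B$ to a Grassmannian. The vertical bundle of $p$ is the pull-back of the globally generated
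bundle $\cV=\ft_\C/F$ on $B$.

The finite stabilizers preserve the volume form and act trivially on $\cV$, so they act on transversals through
${\rm SL}(d,\C)$. Hence the action is free outside codimension two, $B$ has canonical Gorenstein singularities, and
\begin{equation}\label{KB}
K_B\simeq\det\cV .
\end{equation}

\begin{proposition}\label{big}
The line bundle $K_B$ is big.
\end{proposition}

\begin{proof}
Apply Lemma \ref{integrals} with $S$ a basis of $\fk$. It gives $d$ independent meromorphic functions $h_j$ on $B$,
and a nonzero $\T$-invariant holomorphic tensor $s$ on $M$ with all $h_js$ holomorphic. In particular $B$ is Moishezon.
Let $\pi\colon B'\to B$ be a projective resolution, and let $E$ be the sum of its exceptional divisors.

The tensor bundles of $M$ are filtered, with graded pieces pulled back from tensor products of $TB$, $T^*B$, $\cV$ and
$\cV^*$. The leading term of $s$ is a nonzero section $\overline s$ of such a product, and all $h_j\overline s$ are
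holomorphic. Let $\mathcal E$ be the corresponding product of $TB'$, $T^*B'$, $\pi^*\cV$ and $\pi^*\cV^*$. For large
$m$, the sections $\overline s$ and $h_j\overline s$ lie in a line subsheaf of $\mathcal E(mE)$. This line subsheaf is big.

Suppose that $K_B$ is not big. Then the effective divisor $\pi^*K_B+E$ is not big. By \cite{BDPP} there is a nonzero
movable curve class $\alpha$ vanishing on it, hence on $\pi^*K_B$, on each component of $E$, and on $K_{B'}$.
The globally generated bundle $\pi^*\cV$ is then $\alpha$-semistable of slope zero. So is $T^*B'$: since $K_{B'}$ is
effective, its torsion-free quotients have pseudoeffective determinant \cite{CP}. Tensor products of
$\alpha$-semistable bundles are $\alpha$-semistable \cite{GKP}. So $\mathcal E(mE)$ is $\alpha$-semistable of slope zero.
This is a contradiction, because a big line bundle has positive degree on $\alpha$.
\end{proof}

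\begin{proof}[Proof of Theorem \ref{sc}]
By \eqref{KB} and Proposition \ref{big}, the bundle $K_B$ defines a crepant birational morphism $B\to B_0$, where $B_0$
is projective with canonical singularities and $K_{B_0}$ is ample. There is a smooth Zariski open set $U\subset B_0$,
with complement of codimension at least two, which is identified with an open set of $B$ over which $\T$ acts freely.
Let $C\subset U$ be a smooth compact curve which is a complete intersection of pluricanonical divisors. All degrees
below are taken on $C$. We shall show that $F$ is constant.

\smallskip
\emph{Endomorphisms of $TU$.} The tangent sheaf of $B_0$ is polystable with respect to $K_{B_0}$ \cite{Gu}. So
$TU=\bigoplus_iT_i$, where each $T_i$ is stable, of rank $d_i$ say, and all have the same negative slope. Let $P_i$ be
the projection onto $T_i$. The $T_i$ are pairwise non-isomorphic. Indeed, $c_1(T_i)$ lies in the summand
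${\rm H}^1(U,T_i^*)$ of ${\rm H}^1(U,T^*U)$ \cite[Lemma 3.1]{Be}, so $T_i\simeq T_j$ with $i\neq j$ would give
$\deg T_i=0$. Hence $U$ has no nonzero holomorphic vector field, and every holomorphic endomorphism of $TU$ is a linear
combination of the $P_i$.

For $v\in\ft_\C$, consider the $\T$-invariant holomorphic endomorphism $\mu(v)=\nabla\xi_v$ of $TM$. For
$w\in\ft_\C$, the projection of $\mu(v)\xi_w$ is a holomorphic vector field on $U$, so it is zero. Thus $\mu(v)$
preserves the vertical bundle. It induces an endomorphism of $\cV$, still denoted by $\mu(v)$, and an endomorphism
\[
\overline\mu(v)=\sum_i\chi_i(v)P_i
\]
of $TU$, where the $\chi_i$ are linear forms on $\ft_\C$. The value of $\overline\mu(v)$ at a point depends only on the
value of $\xi_v$ there, since it is given by the second fundamental form of the vertical bundle. So each $\chi_i$
vanishes on every $F_x$ and defines a homomorphism $\cV\to\cO_B$.

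\smallskip
\emph{A curvature identity.} Choose a smooth connection on the principal $\T$-bundle $p^{-1}(U)\to U$ whose horizontal
spaces are complex. Let $\Omega$ be its $\ft$-valued curvature form, and put
\[
\delta=\frac1{2\pi\sqrt{-1}}\int_C\Omega\ \in\ \ft_\C .
\]
Let $X,Y,Z$ be local holomorphic vector fields on $U$, with horizontal lifts $X^h,Y^h,Z^h$. Then
$[\overline Z^h,X^h]=\Omega(X,\overline Z)^\sharp$. The connection $\nabla+\dbar$ on $TM$ has curvature of type $(2,0)$.
Since $\nabla$ is torsionfree, the derivative along $v^\sharp$ of a smooth $\T$-invariant section $\sigma$ of $TM$ is
$\mu(v)\sigma$. For such $\sigma$ we therefore have
\begin{equation}\label{curv}
\dbar_{\overline Z^h}\nabla_{X^h}\sigma=\nabla_{X^h}\dbar_{\overline Z^h}\sigma+\mu(\Omega(X,\overline Z))\,\sigma .
\end{equation}
We use this through the Chern--Weil formula. If $D$ is a smooth $(1,0)$-connection on a holomorphic bundle, and if the
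endomorphism $\sigma\mapsto\dbar_{\overline Z}D_X\sigma$ on holomorphic sections has trace $b(X,\overline Z)$, then the
bundle has degree $\frac1{2\pi\sqrt{-1}}\int_Cb$.

\smallskip
\emph{The eigenvalues of $\overline\mu(\delta)$ are negative.} Define a connection on $TU$ by
$D_XY=dp(\nabla_{X^h}Y^h)$. We have $\dbar_{\overline Z^h}Y^h=\xi_{\Omega(Y,\overline Z)}$. With
$a_i=\chi_i(\Omega)^{1,1}$, equation \eqref{curv} gives
\[
\dbar_{\overline Z}D_XY=\sum_i\big(a_i(Y,\overline Z)P_iX+a_i(X,\overline Z)P_iY\big).
\]
For $j\neq i$, the expression $P_iD_XP_jY$ is a tensor. Taking its trace in $X$ shows that the form
$d_i\,a_i(P_j\,\cdot,\cdot)$ is $\dbar$-exact. So its integral over $C$ is zero. For the connection $P_iD$ on $T_i$ we
get $b=d_ia_i+a_i(P_i\,\cdot,\cdot)$. Since $\sum_jP_j={\rm Id}$, it follows that
\[
(d_i+1)\chi_i(\delta)=\deg T_i<0 .
\]

\smallskip
\emph{The eigenvalues of $\mu(\delta)$ on the nontrivial part of $\cV$ are nonnegative.} Let $\cV_+\subset\cV$ be the
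common kernel of all homomorphisms $\cV\to\cO_B$. As $\cV$ is globally generated and $B$ is compact, $\cV_+$ is a
direct summand with trivial complement. It is preserved by every $\mu(v)$ and killed by every $\chi_i$.

The characteristic polynomial of $\mu(\delta)|_{\cV_+}$ is constant on $B$. Let $W\subset\cV_+$ be the generalized
eigenbundle of an eigenvalue $\lambda$, and let $P_W\colon\cV\to W$ be a holomorphic projection. If $\sigma$ is a local
section of $W$, then $\nabla_{X^h}\sigma$ is vertical, because all $\chi_i(\sigma)$ vanish. So
$D_X\sigma=P_W\nabla_{X^h}\sigma$ is a connection on $W|_U$. By \eqref{curv} it has $b=\ell(\Omega)^{1,1}$, where
$\ell(v)=\tr(P_W\mu(v)|_W)$ is a holomorphic function on $B$, hence a constant. Thus
\[
\deg W=\ell(\delta)=\lambda\,{\rm rank}\,W .
\]
As $W$ is globally generated, $\lambda\geq0$.

\smallskip
\emph{Conclusion.} Let $x\in p^{-1}(U)$ and $v\in F_x$. Every homomorphism $\cV\to\cO_B$ sends $\xi_v$ to a constant,
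which is zero because $\xi_v(x)=0$. So $\xi_v$ is a section of $\cV_+$. At $x$, the endomorphism $\mu(v)$ kills the
vertical space, and induces the derivative
\[
N\colon T_{p(x)}U\longrightarrow(\cV_+)_{p(x)}
\]
of this section at its zero. The flow of $\xi_v$ fixes $x$ and preserves $\mu(\delta)$. So $\mu(v)$ and $\mu(\delta)$
commute at $x$, which means that $N\overline\mu(\delta)=\mu(\delta)N$. By the two previous steps,
$\overline\mu(\delta)$ and $\mu(\delta)|_{\cV_+}$ have no common eigenvalue. Hence $N=0$.

This says that the map from $U$ to the Grassmannian defined by $F$ has zero differential. So $\cV$ is trivial, and $K_B$
is trivial by \eqref{KB}. As $d>0$, this contradicts Proposition \ref{big}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{schwarz}]
Realize $\mathfrak H_g$ as the bounded domain of symmetric matrices $Z$ with $I-Z\overline Z>0$. Then $\psi$ is the
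pull-back of the invariant K\"ahler form with potential
\[
-\log\det(I-Z\overline Z)=\tr(Z\overline Z)+\tfrac12\tr(Z\overline ZZ\overline Z)+\cdots .
\]
At the origin, the metric is $\tr(X\overline X)$ and the bisectional curvature is
\[
R(X,\overline X,X',\overline{X'})=-\tr(X\overline XX'\overline{X'})-\tr(X\overline{X'}X'\overline X).
\]
Fix a point of $Y$. We may assume that $\tau$ sends it to the origin. Let $X_\alpha$ be the images under $d\tau$ of a
unitary frame. The matrix $S=\sum_\alpha X_\alpha\overline{X_\alpha}$ is Hermitian, with trace $e=\tr_\omega\psi$, and
\[
\sum_{\alpha,\beta}R(X_\alpha,\overline{X_\alpha},X_\beta,\overline{X_\beta})
=-\tr S^2-\tr\overline S^2=-2\tr S^2 .
\]
The Chern--Lu formula and the bound $\Ric\omega\geq-\omega$ give
\[
\tr_\omega(\sqrt{-1}\,\partial\dbar e)\geq|\nabla d\tau|^2-e+2\tr S^2\geq|\nabla d\tau|^2-e+\frac{2e^2}{g}.
\]
At a maximum of $e$ this yields $e\leq g/2$.

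Suppose that $Y=\cH$ and $e\equiv g/2$. Then $\nabla d\tau=0$ and $X_1\overline{X_1}=I/2$. The map $t\mapsto tI_g$ also
has $e\equiv g/2$, so it has the same two properties. By Takagi's factorization, the isotropy group ${\rm U}(g)$ acts
transitively on the symmetric matrices $X$ with $X\overline X=I/2$. So, after composing $\tau$ with an element of
${\rm Sp}(2g,\R)$, the two maps have the same one-jet at a point. Both are totally geodesic, so they coincide.
\end{proof}

\end{document}
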